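# The Dantzig selector at the optimal sample size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random design regression with a bounded, well-conditioned dictionary of $N$ functions, such as the Fourier or Walsh system. We prove that the Dantzig selector satisfies the sparsity oracle inequality with the minimax remainder $\sigma\sqrt{d\log(eN/d)/n}$ as soon as $n\gtrsim d\log N$. Both the remainder and the sample size are optimal, and the restricted isometry property can fail at this sample size. Earlier results lose logarithmic factors either in the sample size or in the error. As a consequence, $O(k\log N)$ random samples suffice for $\ell_2/\ell_2$ sparse Fourier recovery on every finite abelian group of order $N$, given an estimate of the tail norm.

## 1. Introduction

Let $(X,Y),(X_1,Y_1),\dots,(X_n,Y_n)$ be i.i.d. with law $P$ and $\mathbb EY^2<\infty$. Let $P_n$ be the empirical measure and $f_*(X)=\mathbb E[Y\mid X]$. Fix a dictionary $h=(h_1,\dots,h_N)$ of real functions of $X$, with $N\ge2$, and put $f_u=\langle u,h\rangle$. Let $f_0$ be the $L_2(P)$ projection of $f_*$ onto the span of the dictionary.

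We write $\mu F=\int F\,d\mu$, $\|F\|_\mu=(\mu F^2)^{1/2}$ and $\|\cdot\|_n=\|\cdot\|_{P_n}$. The $\ell_p$ norm of a vector is $|u|_p$. Throughout, $1\le d\le N$ is an integer and
$$L=\log(eN/d).$$

A *Dantzig selector* [5] with parameter $\varepsilon>0$ is any solution $\hat\lambda$ of
$$\min|\lambda|_1\quad\text{subject to}\quad |P_n[(Y-f_\lambda)h]|_\infty\le\varepsilon .$$
A *Lasso solution* is any minimizer of $\|Y-f_\lambda\|_n^2+2\varepsilon|\lambda|_1$.

The dictionary satisfies the sparse Riesz condition $R(m,\kappa)$ if
$$\kappa^{-1}|u|_2\le\|f_u\|_P\le\kappa|u|_2\qquad\text{for all $m$-sparse }u .$$
This is a condition on the population. Orthonormal systems satisfy $R(m,1)$ for every $m$.

### 1.1 Previous results

Koltchinskii [13] proved oracle inequalities of the form
$$\|f_{\hat\lambda}-f_*\|_P\le\|f_{\bar\lambda}-f_*\|_P+C\sqrt d\,\varepsilon$$
for $d$-sparse oracles $\bar\lambda$ and $\varepsilon\gtrsim\sigma\sqrt{\log N/n}$. To reach $d$ of order $n/\log N$, his Theorems 1 and 2 need the $L_1$ and $L_2$ norms to be equivalent on a cone containing the sparse vectors. For Walsh functions the ratio of these norms can be $\sqrt d$. His Theorem 3 avoids this assumption but requires $n\gtrsim d^2\log N$.

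The table lists the main results for a bounded orthonormal dictionary, a $d$-sparse target with $d\ge 2$, and Gaussian noise of variance $\sigma^2$. The second and third rows come from restricted isometry estimates.

| Source | Sample size | $\ell_2$ error |
|---|---|---|
| Koltchinskii [13, Theorem 3] | $d^2\log N$ | $\sigma\sqrt{d\log N/n}$ |
| Haviv–Regev [11]; Brugiapaglia–Dirksen–Jung–Rauhut [3] | $d\log^2d\,\log N$ | $\sigma\sqrt{d\log N/n}$ |
| Burstein–Iosevich–Krause [4] (2026), flat orthogonal transforms | $d\log d\,\log(eN/d)$ | $\sigma\sqrt{d\log N/n}$ |
| Candès–Plan [6, Theorem 1.3] | $d\log N$ | $\mathrm{polylog}(N)\,\sigma\sqrt{d\log N/n}$ |
| **This paper** | $d\log N$ | $\sigma\sqrt{d\log(eN/d)/n}$ |

Bellec, Lecué and Tsybakov [1] obtained the minimax rate $\sigma\sqrt{dL/n}$ for the Lasso, under a restricted eigenvalue condition on the sampled design.

Arguments that hold uniformly over sparse vectors cannot improve on [4]. Błasiok, Lopatto, Luh, Marcinek and Rao [2] showed that a random set of $c\,d\log d\,\log(N/d)$ Walsh rows typically annihilates a nonzero $d$-sparse vector. Their range includes $d\asymp N^\theta$ for fixed $0<\theta<1$. In that case our sample size is below the restricted isometry threshold by a factor of order $\log N$.

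### 1.2 New results

**Theorem 1.** *For every $\kappa\ge1$ there is an integer $C=C(\kappa)$ with the following property. Let $K\ge1$, $t\ge1$, $\sigma\ge0$ and $\varepsilon>0$. Assume that $|h_k|\le K$ for all $k$ and that $R(Cd,\kappa)$ holds. Fix a $d$-sparse vector $\bar\lambda$ such that*
$$\|f_{\bar\lambda}-f_0\|_P\le\sqrt d\,\varepsilon\qquad\text{or}\qquad\max_k|P[(f_{\bar\lambda}-f_*)h_k]|\le\varepsilon/2. \tag{1}$$
*Put $\zeta=Y-f_{\bar\lambda}(X)$ and assume $\max_k\|\zeta h_k\|_P\le\sigma$. If*
$$n\ge CK^2d\,(\log(KN)+t),\qquad\varepsilon\ge C\sigma\sqrt{\frac{L+t}{n}}, \tag{2}$$
*then, with probability at least $1-e^{-t}-\Pr\{\max_k\|\zeta h_k\|_n>\sigma\}$, every Dantzig selector satisfies*
$$\|f_{\hat\lambda}-f_{\bar\lambda}\|_P+|\hat\lambda-\bar\lambda|_2+d^{-1/2}|\hat\lambda-\bar\lambda|_1\le C\sqrt d\,\varepsilon. \tag{3}$$
*In particular, $\|f_{\hat\lambda}-f_*\|_P\le\|f_{\bar\lambda}-f_*\|_P+C\sqrt d\,\varepsilon$. The same statement holds for the Lasso.*

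Only second moments of the noise are involved, and the noise may depend on $X$. The oracle $\bar\lambda$ need not be feasible for the Dantzig program. Up to the factor $1/2$, the second alternative in (1) is condition (2.4) of [13].

In Corollaries 2 and 3, $\hat\lambda$ may be either estimator.

**Corollary 2 (minimax rate).** *Let $Y=f_{\lambda^*}(X)+\xi$, where $\lambda^*$ is $d$-sparse and $\xi\sim N(0,\sigma_0^2)$, $\sigma_0>0$, is independent of $X$. Let $t\ge1$. For a suitable $C=C(\kappa)$, assume $R(Cd,\kappa)$, $\varepsilon\ge C\sigma_0\sqrt{(L+t)/n}$, and one of the following:*

1. *$|h_k|\le K$ for all $k$, with $K\ge1$, and $n\ge CK^2d(\log(KN)+t)$;*
2. *$\|h_k(X)\|_{\psi_\alpha}\le B$ for all $k$, with $\alpha\in\{1,2\}$, and $n\ge C'(\kappa,B)\,d\,(\log(nN)+t)^{1+2/\alpha}$.*

*Then (3) holds with $\bar\lambda=\lambda^*$, with probability at least $1-3e^{-t}$.*

**Corollary 3 (no sparsity assumption).** *Let the dictionary be orthonormal and bounded by $K$. Let $f_*=f_{\lambda^*}$ with $\lambda^*\in\mathbb R^N$ arbitrary, and let $\mathbb E(Y-f_*(X))^2\le\sigma_0^2$. For a suitable absolute constant $C$, suppose that*
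$$\sum_k\min\{(\lambda_k^*)^2,\varepsilon^2\}\le d\varepsilon^2,\qquad n\ge CK^2d\log(KN),\qquad\varepsilon\ge CK\sigma_0\sqrt{L/n}.$$
*Then $|\hat\lambda-\lambda^*|_2^2\le Cd\varepsilon^2$ with probability at least $0.9$.*

When $d$ is the least integer satisfying the first condition, this is the ideal-risk inequality of [5] and [13, Corollary 3], up to an additive $C\varepsilon^2$.

**Corollary 4 (sparse Fourier recovery).** *Let $F$ be a fixed complex function on a finite abelian group of order $N$, with Fourier coefficient vector $\widehat F$. Suppose we are given $\tau>0$ such that $\widehat F$ is within $\ell_2$ distance $\tau$ of a $k$-sparse vector. From the values of $F$ at $O(k\log N)$ independent uniform points, two linear programs produce a vector within $\ell_2$ distance $C\tau$ of $\widehat F$, with probability at least $0.8$. All constants are absolute.*

For arbitrary groups, the previous sample bound was $O(k\log k\,\log(eN/k))$, which follows from [4]. The dimension-independent algorithms of [7, 15] use $O(k\log k\log N)$ samples, and [7] raises the removal of the factor $\log k$ as a question. The bound $O(k\log N)$ was known in fixed dimension [12]. Those algorithms are faster and give finer guarantees; our improvement concerns the number of samples.

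Neither the rate nor the sample size can be improved, by any estimator.

**Proposition 5 (optimality).** *Consider the Walsh dictionary with uniform design and independent $N(0,1)$ noise. Suppose that $dL$ exceeds an absolute constant. If an estimator has $\ell_2$ error at most $A\sqrt{dL/n}$ with probability at least $3/4$ for every $d$-sparse target, then $A\ge c$ and $n\ge c(A)\,d\log N$, where $c>0$ is absolute and $c(A)>0$.*

**Scope.** The oracle is fixed before the sample is drawn, which is unavoidable by [2]. We need a two-sided Riesz condition, as in [13, Proposition 1 and Corollary 6], whereas [13, Theorem 3] uses only a lower bound. As in [13], but unlike [6], $\varepsilon$ must dominate the approximation error. For Gaussian dictionaries, the sample size in [13, Theorem 2] remains smaller than that in Corollary 2.

### 1.3 Method

With $n\asymp d\log N$, the design still controls vectors supported on a fixed set $J$ of size $O(d)$ together with $d/L$ arbitrary further coordinates (Lemma 8). Compared with restricted isometry, this loses a factor $\sqrt L$ on the $\ell_1$ mass outside $J$.

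We recover this factor by comparing $\hat\lambda$ with the solution of a population program, a device used for penalized estimators in [14]. On a fixed set $J$ no union bound is needed, so the empirical fluctuations there have mean square of order $\varepsilon^2/L$. Linear programming duality transfers this gain to the mass of $\hat\lambda$ outside $J$.

Such a second-moment gain holds only with constant probability. To reach probability $1-e^{-t}$, we run the argument under a measure that is carried by the failure event (Lemma 6).

## 2. A tilting lemma

The next lemma says that any event that is not too rare carries a measure that behaves, for linear statistics, like an i.i.d. sample from a law close to $P$. Its extremal proof is similar in spirit to the wringing arguments of Dueck and Ahlswede, and to the passage to spread families in work on sunflowers.

**Lemma 6.** *Let $(\Omega,P)$ be a probability space and let $\mathcal E\subset\Omega^n$ satisfy $P^n(\mathcal E)\ge e^{-t}$. There are a probability measure $\nu$ on $\Omega^n$ with $\nu(\mathcal E)=1$ and a probability measure $Q=\phi^2P$, $\phi\ge0$, such that:*

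* *(a) $\mathbb E_\nu e^{nP_nF}\le(Qe^{2F})^{n/2}$ for bounded $F$;*
* *(b) $\mathbb E_\nu P_nF=QF$ for $F\ge0$, and $\mathbb E_\nu(P_nF-QF)^2\le2QF^2/n$ for $F\in L_2(Q)$;*
* *(c) $\|\phi-1\|_P^2\le2t/n$;*
* *(d) $\nu(\mathcal B)\le e^t\sqrt{P^n(\mathcal B)}$ for every event $\mathcal B$.*

*Proof.* Maximize
$$\Psi(\phi)=\int_{\mathcal E}\phi^{\otimes n}\,dP^n$$
over the weakly sequentially compact set $\{\phi\ge0:\|\phi\|_P\le1\}$. If $\phi_j\to\phi$ weakly in this set, then $\phi_j^{\otimes n}\to\phi^{\otimes n}$ weakly in $L_2(P^n)$: the sequence is bounded, and it converges against product functions, whose span is dense. So a maximizer $\phi$ exists. It satisfies $\Psi(\phi)\ge\Psi(1)\ge e^{-t}$, and $\|\phi\|_P=1$ by homogeneity. Put
$$d\nu=\Psi(\phi)^{-1}1_{\mathcal E}\,\phi^{\otimes n}\,dP^n .$$

Maximality and homogeneity give
$$\mathbb E_\nu e^{nP_nF}=\frac{\Psi(\phi e^F)}{\Psi(\phi)}\le\|\phi e^F\|_P^n,$$
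which is (a).

For bounded $F$, the smooth function $\theta\mapsto\frac n2\log Qe^{2\theta F}-\log\mathbb E_\nu e^{\theta nP_nF}$ is nonnegative and vanishes at $0$. Its first derivative at $0$ is therefore zero and its second is nonnegative. That is,
$$\mathbb E_\nu P_nF=QF,\qquad n^2\operatorname{Var}_\nu(P_nF)\le2n\operatorname{Var}_Q(F).$$
Truncation, with monotone convergence and Fatou's lemma, gives (b).

Since $(P\phi)^n\ge\Psi(\phi)\ge e^{-t}$, we have $\|\phi-1\|_P^2=2-2P\phi\le2t/n$. Finally, (d) is the Cauchy–Schwarz inequality. ∎

**Lemma 7.** *Let $\nu,Q$ be as in Lemma 6. Fix $J\subset\{1,\dots,N\}$ and $F=(F_1,\dots,F_N)$ with $\max_k\|F_k\|_Q\le S$. Outside an event of $\nu$-probability at most $1/10$, the inequality $\max_k\|F_k\|_n\le S$ implies*
$$|\langle(P_n-Q)F,u\rangle|\le\frac{11S}{\sqrt n}\Big(\sqrt{d+|J|}\,|u|_2+\sqrt L\,|u_{J^c}|_1\Big)\qquad\text{for all }u .$$

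*Proof.* We may assume $S>0$. Put
$$M=S\sqrt{n/L},\qquad \tau=S\sqrt{L/n},\qquad G_k=F_k1\{|F_k|\le M\},\qquad T_k=(P_n-Q)G_k .$$
Since $|F_k-G_k|\le F_k^2/M$, the inequality $\|F_k\|_n\le S$ implies $|(P_n-Q)F_k|\le|T_k|+2\tau$.

Apply (a) to $\pm(G_k-QG_k)/(4M)$, and use $e^x\le1+x+x^2$ for $|x|\le1$. This gives $\mathbb E_\nu\exp(L|T_k|/(4\tau))\le2e^{L/8}$. Since $x_+^2\le e^x$,
$$\mathbb E_\nu(|T_k|-5\tau)_+^2\le\Big(\frac{4\tau}L\Big)^2\,2e^{L/8-5L/4}\le\frac{32S^2}{n}e^{-L}\le\frac{12dS^2}{nN}.$$

Define $V_k=|(P_n-Q)F_k|$ for $k\in J$ and $V_k=(|T_k|-5\tau)_+$ for $k\notin J$. By (b) and the last display, $\mathbb E_\nu|V|_2^2\le12(d+|J|)S^2/n$. When $\max_k\|F_k\|_n\le S$, we have
$$|\langle(P_n-Q)F,u\rangle|\le|V|_2|u|_2+7\tau|u_{J^c}|_1 .$$
Markov's inequality for $|V|_2^2$ completes the proof. ∎

## 3. A lower isometry with a fixed block

The next lemma is a sharpened, one-sided form of the "weak RIP" of Candès and Plan [6]. Its proof uses the multiscale descent method of Burstein, Iosevich and Krause [4], in which one potential pays for the corrections at all scales. We replace their entropy by a mixed $\ell_2$–$\ell_r$ potential, of the kind used in $p$-norm perceptron algorithms, so that the block $J$ does not pay the factor $L$.

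**Lemma 8.** *Assume $|h_k|\le K$ for all $k$. Fix $J\subset\{1,\dots,N\}$ and $s\ge1$. With probability at least $1-e^{-s}$, for all $u\in\mathbb R^N$,*
$$\|f_u\|_P^2\le288\|f_u\|_n^2+C_0K^2\,\frac{\log(en)+s}{n}\Big((d+|J|)|u|_2^2+L|u_{J^c}|_1^2\Big),$$
*where $C_0$ is an absolute constant.*

*Proof.* By scaling, take $K=1$. Put $D=d+|J|$, $r=2L\ge2$ and $q=r/(r-1)$.

**The potential.** The functions
$$\Phi(\theta)=\frac{|\theta_J|_2^2}{4D}+\frac{|\theta_{J^c}|_r^2}{4rN^{2/r}},\qquad\Phi^*(u)=D|u_J|_2^2+rN^{2/r}|u_{J^c}|_q^2$$
are convex conjugates. For $r\ge2$ we have the standard inequality (see [10])
$$|a+b|_r^2\le|a|_r^2+\langle\nabla|a|_r^2,b\rangle+(r-1)|b|_r^2 .$$
It yields
$$\Phi(\theta+b)\le\Phi(\theta)+\langle\nabla\Phi(\theta),b\rangle+\tfrac12|b|_\infty^2. \tag{4}$$

By Hölder's inequality, $|v|_q\le|v|_1^{1-2/r}|v|_2^{2/r}$. Also $(NL/d)^{1/r}\le e$. Hence $N^{1/r}|v|_q\le e\max\{|v|_1,\sqrt{d/L}\,|v|_2\}$, and so
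$$\Phi^*(u)\le15\big(D|u|_2^2+L|u_{J^c}|_1^2\big).$$
By homogeneity, it suffices to prove that, with probability at least $1-e^{-s}$,
$$\|f_u\|_P^2\le288\|f_u\|_n^2+2\Delta\quad\text{whenever }\Phi^*(u)\le1, \tag{5}$$
where $\Delta=c_0(\log(en)+s)/n$ and $c_0\ge8$ is a large absolute constant. For such $u$ we have $|f_u|\le|u|_1\le\sqrt{2\Phi^*(u)}\le\sqrt2$.

**Encoding level sets.** Fix points $x_1,\dots,x_{2n}$. Consider words in the alphabet of $4n+1$ letters consisting of the pairs $(i,\pm)$, $1\le i\le2n$, and a letter $\downarrow$. A word is read starting from the state $(\theta,j)=(0,0)$. The letter $(i,\pm)$ adds $\pm2^{-j}h(x_i)$ to $\theta$, and $\downarrow$ increases $j$ by one. A word $\omega$ with final state $(\theta,j)$ defines the set
$$I(\omega)=\{i\le2n:|\langle\nabla\Phi(\theta),h(x_i)\rangle|>2\cdot2^{-j}\}.$$

Given $u$ with $\Phi^*(u)\le1$, build a word in stages $j=0,1,\dots$ as follows. In stage $j$, as long as some $i$ satisfies
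$$|\langle u-\nabla\Phi(\theta),h(x_i)\rangle|>2^{-j},$$
append $(i,\pm)$ with the sign of this inner product. When there is no such $i$, call the current word $\omega_j$ and append $\downarrow$.

The quantity $\langle\theta,u\rangle-\Phi(\theta)$ starts at $0$ and never exceeds $\Phi^*(u)\le1$. By (4), each correction in stage $j$ increases it by at least $4^{-j}/2$. Hence every stage ends, and the numbers $m_j$ of corrections satisfy $\sum_j4^{-j}m_j\le2$. The word $\omega_j$ has length $\ell_j=j+\sum_{i\le j}m_i$. Therefore
$$\sum_{j\ge0}4^{-j}\ell_j\le4,\qquad\{i:|f_u(x_i)|>3\cdot2^{-j}\}\subset I(\omega_j)\subset\{i:|f_u(x_i)|>2^{-j}\}. \tag{6}$$

**Random halves.** Let $H$ contain one element of each pair $\{i,n+i\}$, chosen uniformly and independently. For a fixed set $I$,
$$\mathbb E\exp\big(\tfrac12|I\setminus H|-\tfrac32|I\cap H|\big)\le1,$$
because each pair contributes a factor $1$, $e^{-1}$ or $(e^{1/2}+e^{-3/2})/2<1$. There are $(4n+1)^\ell$ words of length $\ell$. By a union bound, with probability at least $1-e^{-s}/2$, every word $\omega$ of every length $\ell$ satisfies
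$$|I(\omega)\setminus H|\le3|I(\omega)\cap H|+2\big(s+\log4+\ell\log(8n+2)\big).$$
Apply this to $\omega_j$, multiply by $4^{-j}$ and sum over $j$. For $|y|\le\sqrt2$,
$$\sum_{j\ge0}4^{-j}1\{|y|>3\cdot2^{-j}\}\ge\frac{y^2}{36},\qquad\sum_{j\ge0}4^{-j}1\{|y|>2^{-j}\}\le\frac43y^2 .$$
Together with (6), this gives, simultaneously for all $u$ with $\Phi^*(u)\le1$,
$$\frac1n\sum_{i\notin H}f_u(x_i)^2\le\frac{144}n\sum_{i\in H}f_u(x_i)^2+\Delta. \tag{7}$$

**Symmetrization.** Now let the $x_i$ be independent copies of $X$. The two halves are then independent samples of size $n$. Suppose that (5) fails for the sample indexed by $H$, and fix a witness $u$ from a countable dense subset of $\{\Phi^*\le1\}$. Then $\|f_u\|_P^2>16/n$ and $f_u^2\le2$. By Chebyshev's inequality, the left side of (7) is at least $\|f_u\|_P^2/2$ with conditional probability at least $1/2$. In that case (7) fails. Hence (5) fails with probability at most $e^{-s}$. ∎

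## 4. Proof of Theorem 1

Rescale $Y$, $\bar\lambda$ and $\sigma$ so that $\varepsilon=1$. In this section, the constants implied by $\lesssim$ and $O(\cdot)$ depend only on $\kappa$.

We use a parameter $\delta\in(0,1)$, on which these constants do not depend. It is chosen small enough, in terms of $\kappa$, for the finitely many absorptions below. If $C$ is large in terms of $\delta$, then $C\ge\delta^{-2}$ and (2) gives
$$K^2d\,(\log(en)+L+t)\le\delta^2n,\qquad\sigma^2(L+t)\le\delta^2n. \tag{8}$$
To check the term $\log(en)$, put $x=n/(K^2d)\ge C\log(KN)$ and note that $\log(en)\le\log(ex)+2\log(KN)$.

For a measure $\mu$, write
$$g_\mu(\lambda)=\mu[(Y-f_\lambda)h],\qquad\Sigma_\mu=\mu[hh^\top],$$
so that $g_\mu(\lambda+v)=g_\mu(\lambda)-\Sigma_\mu v$. We use the subscript $n$ when $\mu=P_n$. Define the norm
$$[u]=|u|_1+\sqrt d\,|u|_2 .$$

Let $\mathcal E$ be the event that $\max_k\|\zeta h_k\|_n\le\sigma$ and some Dantzig selector has $[\hat\lambda-\bar\lambda]>C_1d$. This event is semialgebraic in $(h(X_i),Y_i)_{i\le n}$, hence measurable.

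Suppose that $P^n(\mathcal E)\ge e^{-t}$, and take $\nu,Q,\phi$ from Lemma 6. We shall find a sample in $\mathcal E$ on which every Dantzig selector has $[\hat\lambda-\bar\lambda]\lesssim d$, with a constant independent of $C_1$. For large $C_1=C_1(\kappa)$ this is a contradiction. Hence $P^n(\mathcal E)<e^{-t}$, and (3) follows from the upper bound for $\mu=P$ in (9) below.

### Step 1. The law $Q$ inherits the hypotheses

For $\mu\in\{P,Q\}$ and all $u\in\mathbb R^N$,
$$\kappa^{-1}|u|_2-O(\delta)\frac{|u|_1}{\sqrt d}\le\|f_u\|_\mu\le\kappa|u|_2+O(\delta)\frac{|u|_1}{\sqrt d}. \tag{9}$$

For $\mu=P$, split $u$ into blocks of $Cd$ coordinates in decreasing order of magnitude. The $\ell_2$ norms of the blocks after the first sum to at most $|u|_1/\sqrt{Cd}$. Applying $R(Cd,\kappa)$ to each block gives (9). For $\mu=Q$, use (8) and the bound
$$\big|\|f_u\|_Q-\|f_u\|_P\big|\le\|(\phi-1)f_u\|_P\le K|u|_1\sqrt{2t/n}.$$

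We record a consequence of (9):
$$\|f_u\|_Q^2+|u|_1\lesssim\sqrt d\,|u|_2+d\quad\Longrightarrow\quad[u]\lesssim d. \tag{10}$$
Indeed, the hypothesis and (9) give $|u|_2\lesssim(\sqrt d|u|_2+d)^{1/2}+\delta|u|_2+\sqrt d$. So $|u|_2\lesssim\sqrt d$, and then $|u|_1\lesssim d$.

Since $\nu(\mathcal E)=1$, Lemma 6(b) gives $\|\zeta h_k\|_Q\le\sigma$. Thus $g_Q$ is well defined, and
$$|(Q-P)[\zeta h_k]|=|P[(\phi-1)(\phi+1)\zeta h_k]|\le2\sigma\sqrt{2t/n}\le3\delta .$$
Either alternative in (1) gives $|\langle g_P(\bar\lambda),u\rangle|\le\frac12|u|_1+\sqrt d\,\|f_u\|_P$. Therefore
$$|\langle g_Q(\bar\lambda),u\rangle|\le\big(\tfrac12+O(\delta)\big)|u|_1+\kappa\sqrt d\,|u|_2. \tag{11}$$

We also need a way to construct feasible points. For $\mu\in\{Q,P_n\}$, $\lambda\in\mathbb R^N$ and $a>0$, there is a vector $v$ with $g_\mu(\lambda+v)\in a\,\partial|v|_1$. In particular,
$$|g_\mu(\lambda+v)|_\infty\le a,\qquad\|f_v\|_\mu^2+a|v|_1=\langle g_\mu(\lambda),v\rangle. \tag{12}$$
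To obtain $v$, minimize $\frac12\|f_v\|_\mu^2-\langle g_\mu(\lambda),v\rangle+a|v|_1$. The smooth part is bounded below because $g_\mu(\lambda)\perp\ker\Sigma_\mu$, so a minimizer exists.

### Step 2. The Dantzig program under $Q$

Apply (12) with $\mu=Q$, $\lambda=\bar\lambda$ and $a=3/4$, and put $\lambda^1=\bar\lambda+v$. By (11), $\|f_v\|_Q^2+\frac18|v|_1\le\kappa\sqrt d|v|_2$. Using (10), we obtain
$$|g_Q(\lambda^1)|_\infty\le\tfrac34,\qquad[\lambda^1-\bar\lambda]\lesssim d .$$

Let $\lambda^0$ minimize $|\lambda|_1$ subject to $|g_Q(\lambda)|_\infty\le1$. Put $g^0=g_Q(\lambda^0)$ and $u^0=\lambda^0-\bar\lambda$. Since $\bar\lambda$ is $d$-sparse,
$$|u^0|_1-2\sqrt d\,|u^0|_2\le|\lambda^0|_1-|\bar\lambda|_1. \tag{13}$$
The right side is at most $|\lambda^1-\bar\lambda|_1\lesssim d$. Also, by (11),
$$\|f_{u^0}\|_Q^2=\langle g_Q(\bar\lambda)-g^0,u^0\rangle\lesssim[u^0]\lesssim\sqrt d\,|u^0|_2+d .$$
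So (10) gives $[u^0]\lesssim d$.

The optimality conditions of this linear program provide a multiplier $z$ such that
$$w:=\Sigma_Qz\in\partial|\lambda^0|_1,\qquad\langle z,g^0\rangle=|z|_1. \tag{14}$$
Since $|w|_\infty\le1$,
$$\tfrac14|z|_1\le\langle z,g^0-g_Q(\lambda^1)\rangle=\langle w,\lambda^1-\lambda^0\rangle\lesssim d,\qquad\|f_z\|_Q^2=\langle z,w\rangle\le|z|_1 .$$
So (10) gives $[z]\lesssim d$.

Define the set of nearly active coordinates,
$$J=\{k:|g^0_k|>3/4\}\cup\{k:|w_k|>3/4\}.$$
By (14), $J$ contains the supports of $\lambda^0$ and $z$.

We claim that $|J|\lesssim d$. If $[v]\lesssim d$, then (9) gives
$$|\langle\Sigma_Qv,u\rangle|\le\|f_v\|_Q\|f_u\|_Q\lesssim\sqrt d\,|u|_2+\delta|u|_1 .$$
Together with (11), this shows that both $y=w=\Sigma_Qz$ and $y=g^0=g_Q(\bar\lambda)-\Sigma_Qu^0$ satisfy
$$|\langle y,u\rangle|\le\tfrac58|u|_1+O(\sqrt d)\,|u|_2\qquad\text{for all }u .$$
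Take $u$ to be the sign vector of $y$ restricted to $I=\{k:|y_k|>3/4\}$. We get $|I|/8\lesssim\sqrt{d|I|}$, which proves the claim.

### Step 3. Choosing a sample in $\mathcal E$

The objects $Q,\lambda^0,z,J$ are determined by the set $\mathcal E$; they do not depend on the sample. Put $\rho=\sqrt{d/L}\le\sqrt d$ and
$$A=g_n(\lambda^0)-g^0=(P_n-Q)[\zeta h-f_{u^0}h],\qquad B=\Sigma_nz-w=(P_n-Q)[f_zh].$$
We claim that there is a sample in $\mathcal E$ for which, for all $u$,
$$|\langle A,u\rangle|+|\langle B,u\rangle|\lesssim\delta\big(\rho|u|_2+|u_{J^c}|_1\big), \tag{15}$$
$$|u|_2\lesssim\|f_u\|_n+\frac\delta\rho\,|u_{J^c}|_1. \tag{16}$$

For (15), apply Lemma 7 three times: to $F=\zeta h$ with $S=\sigma$, and to $F=f_vh$ with $S=4K\|f_v\|_Q\lesssim K\sqrt d$ for $v\in\{u^0,z\}$. In each case $S\sqrt{L/n}\lesssim\delta$ by (8). In the first case, the condition $\max_k\|F_k\|_n\le S$ holds on $\mathcal E$. In each of the other two, it fails with $\nu$-probability at most $1/16$, by Lemma 6(b) and Markov's inequality. So (15) fails with $\nu$-probability at most $3/10+1/8$.

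For (16), apply Lemma 8 with $s=2t+2$. By Lemma 6(d), its conclusion fails with $\nu$-probability at most $1/e$. When it holds, (8) gives
$$\|f_u\|_P\lesssim\|f_u\|_n+\delta|u|_2+\frac\delta\rho\,|u_{J^c}|_1 .$$
Combining this with (9) and the bound
$$|u|_1\lesssim\sqrt d\,|u|_2+|u_{J^c}|_1 \tag{17}$$
yields (16).

Since $3/10+1/8+1/e<1$, the claim follows. Fix such a sample. The rest of the proof is deterministic.

### Step 4. A nearly optimal feasible point

We first show that
$$\|f_v\|_n^2+\tfrac14|v_{J^c}|_1\le\langle A,v\rangle\quad\Longrightarrow\quad[v]\lesssim\rho\sqrt d. \tag{18}$$
By (15), the hypothesis gives $\|f_v\|_n^2+|v_{J^c}|_1\lesssim\delta\rho|v|_2$. Then (16) gives $|v|_2\lesssim\|f_v\|_n+\delta^2|v|_2$. Hence $|v|_2^2\lesssim\|f_v\|_n^2\lesssim\rho|v|_2$. So $|v|_2\lesssim\rho$ and $|v_{J^c}|_1\lesssim\rho^2$, and (17) proves (18).

Now apply (12) with $\mu=P_n$, $\lambda=\lambda^0$ and $a=1$. The point $\lambda^0+v$ is feasible for the empirical Dantzig program. We have $g_n(\lambda^0)=g^0+A$ and, by the definition of $J$,
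$$\langle g^0,v\rangle\le|v|_1-\tfrac14|v_{J^c}|_1 .$$
So $v$ satisfies the hypothesis of (18). Consequently, every Dantzig selector satisfies
$$|\hat\lambda|_1-|\lambda^0|_1\le|v|_1\lesssim\rho\sqrt d. \tag{19}$$

### Step 5. Duality

Let $u=\hat\lambda-\lambda^0$. We have $w\in\partial|\lambda^0|_1$, and outside $J$ we have $|w_k|\le3/4$ and $\lambda^0_k=0$. Therefore
$$|\hat\lambda|_1-|\lambda^0|_1\ge\langle w,u\rangle+\tfrac14|u_{J^c}|_1. \tag{20}$$
Next, $\Sigma_nu=g^0+A-g_n(\hat\lambda)$ and $|g_n(\hat\lambda)|_\infty\le1$. By (14),
$$\langle w,u\rangle=\langle z,\Sigma_nu\rangle-\langle B,u\rangle\ge\langle A,z\rangle-\langle B,u\rangle .$$
Since $z$ is supported in $J$ and $|z|_2\lesssim\sqrt d$, (15) gives $|\langle A,z\rangle|\lesssim\rho\sqrt d$. Combine these bounds with (19) and (20), bound $\langle B,u\rangle$ by (15), and absorb the term $O(\delta)|u_{J^c}|_1$. We obtain
$$|u_{J^c}|_1\lesssim\rho\,\big(\sqrt d+|u|_2\big). \tag{21}$$

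By (17) and (21), $|u|_1\lesssim\sqrt d|u|_2+d$. Hence
$$\|f_u\|_n^2=\langle g^0+A-g_n(\hat\lambda),u\rangle\le2|u|_1+|\langle A,u\rangle|\lesssim\sqrt d\,|u|_2+d .$$
Insert this and (21) into (16). The factors $\rho$ cancel, and we get
$$|u|_2\lesssim\big(\sqrt d\,|u|_2+d\big)^{1/2}+\delta\big(\sqrt d+|u|_2\big).$$
Thus $|u|_2\lesssim\sqrt d$ and $[u]\lesssim d$. So $[\hat\lambda-\bar\lambda]\le[u]+[u^0]\lesssim d$, which is the required contradiction.

### Step 6. The Lasso

Define $\mathcal E$ using Lasso solutions instead. Step 1 is unchanged.

In Step 2, choose $\lambda^0$ so that $g^0=g_Q(\lambda^0)\in\partial|\lambda^0|_1$. This is the construction of (12) with $\lambda=0$ and $a=1$. Then $\langle g^0,u^0\rangle\ge|\lambda^0|_1-|\bar\lambda|_1$. The identity $\|f_{u^0}\|_Q^2=\langle g_Q(\bar\lambda)-g^0,u^0\rangle$, together with (11) and (13), gives
$$\|f_{u^0}\|_Q^2+\tfrac38|u^0|_1\lesssim\sqrt d\,|u^0|_2 .$$
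So $[u^0]\lesssim d$ by (10). Set $z=w=0$ and define $J$ as before. The bound $|J|\lesssim d$, Step 3 and (18) hold with the same proofs.

A Lasso solution satisfies $g_n(\hat\lambda)\in\partial|\hat\lambda|_1$. With $v=\hat\lambda-\lambda^0$, the argument for (20) gives
$$\langle g_n(\hat\lambda),v\rangle\ge|\hat\lambda|_1-|\lambda^0|_1\ge\langle g^0,v\rangle+\tfrac14|v_{J^c}|_1 .$$
Since $\|f_v\|_n^2=\langle g^0+A-g_n(\hat\lambda),v\rangle$, the hypothesis of (18) holds. So $[v]\lesssim d$, and we reach the same contradiction. ∎

## 5. Proofs of the corollaries

**Corollary 2.** In case 1, take $\bar\lambda=\lambda^*$ and $\sigma=2\kappa\sigma_0$. Since $\|h_k\|_P\le\kappa$ and $(1-x)^{-1/2}\le1+x$ on $[0,1/2]$,
$$\mathbb E\exp\frac{\xi^2h_k^2}{4K^2\sigma_0^2}=\mathbb E\Big(1-\frac{h_k^2}{2K^2}\Big)^{-1/2}\le\exp\frac{\kappa^2}{2K^2}.$$
Chernoff's bound gives
$$\Pr\{\max_k\|\xi h_k\|_n>\sigma\}\le Ne^{-n/(2K^2)}\le e^{-t}.$$
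Theorem 1 now gives (3) with probability at least $1-2e^{-t}$.

In case 2, put $K=C_2(\log(nN)+t)^{1/\alpha}$ and $U=\{\max_k|h_k(X)|>K\}$. Then $p:=P(U)\le2Ne^{-(K/B)^\alpha}$. For large $C_2=C_2(\kappa,B)$ we have $np\le e^{-t}$ and
$$\|f_u1_U\|_P\le\sqrt N\,|u|_2\,\max_k(Ph_k^4)^{1/4}\,p^{1/4}\le\frac{|u|_2}{2\kappa}.$$
So the law $P(\cdot\mid U^c)$ satisfies the same regression model, the bound $|h_k|\le K$, and $R(Cd,2\kappa)$. Case 1 applies to this law. Its $n$-fold product is within $np\le e^{-t}$ of $P^n$ in total variation. ∎

**Corollary 3.** Let $\bar\lambda_k=\lambda_k^*1\{|\lambda_k^*|>\varepsilon\}$. This vector is $d$-sparse, $|\bar\lambda-\lambda^*|_2^2\le d\varepsilon^2$, and $P\zeta^2\le\sigma_0^2+d\varepsilon^2$. Apply Theorem 1 with
$$\kappa=1,\qquad t=3,\qquad\sigma^2=20K^2(\sigma_0^2+d\varepsilon^2).$$
Since $1\le L\le3\log N$, the hypotheses imply (2) when their constant is large enough. By Markov's inequality, $\Pr\{\max_k\|\zeta h_k\|_n>\sigma\}\le1/20$. Finally, $e^{-3}+1/20<0.1$. ∎

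**Corollary 4.** As $\chi$ ranges over the characters, the functions $h_\chi=\operatorname{Re}\chi+\operatorname{Im}\chi$ form a real orthonormal basis bounded by $\sqrt2$. Each of $\operatorname{Re}F$ and $\operatorname{Im}F$ is within $L_2$ distance $\tau$ of a combination of at most $2k$ of these functions. Apply Corollary 3 to each, with $\sigma_0=0$, $\varepsilon=\tau/\sqrt k$ and $d=\min\{3k,N\}$. Parseval's identity gives the result. ∎

## 6. Proof of Proposition 5

The two arguments are standard: Fano's inequality, and the coupon collector obstruction of [8]. Put $x=dL/n$ and $r=A\sqrt x$.

**Fano's inequality.** By the Varshamov–Gilbert bound, there are $M\ge e^{c_1dL}$ unit vectors that are $d$-sparse and have mutual distances at least $1/2$, where $c_1>0$ is absolute. Multiply them by $5r$, and choose the target $\lambda$ uniformly among them. The estimator then identifies $\lambda$ with probability at least $3/4$.

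Each $Y_i$ has second moment $1+25r^2$. Fano's inequality and the Gaussian maximum entropy bound [9] give
$$\tfrac34\log M-\log2\le I\big(\lambda;(Y_i)_i\mid(X_i)_i\big)\le\tfrac n2\log(1+25r^2).$$
When $dL$ exceeds an absolute constant, this implies
$$c_1x\le\log(1+25A^2x).$$
Hence $25A^2\ge c_1$. Also $x$ is bounded above in terms of $A$, that is, $n\ge c(A)\,dL$.

**Coupon collection.** Let $d'$ be the largest power of two not exceeding $d$. Every function of the first $\log_2d'$ coordinates of the cube is $d$-sparse in the Walsh basis. Such a function takes arbitrary values on $d'$ equiprobable cells. Give these values independent $N(0,T^2)$ priors.

If $d'$ exceeds an absolute constant and $n\le\frac12d'\log d'$, then some cell is unsampled with probability at least $1/2$. Given the data, the value on the first such cell is still $N(0,T^2)$. A successful estimator must determine it to within $r\sqrt{d'}$, and the probability of this tends to $0$ as $T\to\infty$. This contradicts the success probability $3/4$.

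So $n\ge c\,d\log d$; for bounded $d$ this is trivial. Since $\log N\le L+\log d$, the two bounds give $n\ge c(A)\,d\log N$. ∎
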